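\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\renewcommand{\O}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Qu}{\mathcal{Q}}
\newcommand{\Vn}{V^{\natural}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remk}{Remark}
\newtheorem*{def-non}{Definition}

\begin{document}

\title[Generation by two conjugacy classes]{On the generation of a finite simple classical group \\ by two conjugacy classes}
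\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite simple classical group whose natural module has dimension $n$, and let $d(x)$ be the dimension of the largest eigenspace of $x \in G$. If $G$ is generated by $x$ and a conjugate of $y$, then $d(x)+d(y) \leqs n$. We prove the converse for all sufficiently large $n$, over every finite field and for elements of arbitrary order. One further condition is needed for symplectic groups in even characteristic, and we assume that $x$ and $y$ are not both close to having a quadratic minimal polynomial, since the converse can then fail. As an application, we determine all the conjugacy classes of $G$ that are total dominating sets for the generating graph. In particular, the class in the $\frac{3}{2}$-generation theorem of Guralnick and Kantor can be replaced by any class that is not excluded by elementary linear algebra.
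\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

Every finite simple group $G$ has a generating pair \cite{St,AG}, and almost every pair generates when $G$ is large \cite{Dix,KLub,LSh95}. Many refinements of these theorems ask for generators in particular conjugacy classes. For example, Liebeck and Shalev \cite{LSh96,LSh02} generate the classical groups of large rank by two elements of given prime orders, not both $2$, and King \cite{King} generates every non-abelian simple group by an involution and an element of prime order. Guralnick and Kantor \cite{GK}, and independently Stein \cite{Stein}, find a single class that contains a generating partner for every non-identity element.

These results describe edges in the \emph{generating graph} $\Gamma(G)$, which joins two non-identity elements when they generate $G$. A set of vertices is a \emph{total dominating set} if it contains a neighbour of each vertex, so the theorem of Guralnick and Kantor says that some conjugacy class has this property. Burness and Harper \cite{BH,BH2} study the \emph{uniform domination number}, the least size of a total dominating set lying in one class. The general upper bounds in that work, like the results in \cite{GK,BGK}, come from specially chosen elements with very few maximal overgroups. This leaves open the question of which classes are total dominating sets at all. It is part of a more basic problem: \emph{which pairs of conjugacy classes of $G$ are joined by an edge of $\Gamma(G)$?}

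In this paper we address this problem for classical groups. Let $V$ be the natural module for $G$, of dimension $n$ over the field $F$, and let $\bar{V} = V \otimes \bar{F}$, where $\bar{F}$ is the algebraic closure. We lift elements of $G$ to $\GL(V)$ and write $d(x)$ for the dimension of the largest eigenspace of $x$ on $\bar{V}$. There are two evident obstructions. If $d(x)+d(y)>n$, then $x$ and $y$ have a common eigenvector. If both have quadratic minimal polynomials, then the composition factors of $\la x,y\ra$ on $\bar{V}$ have dimension at most $2$.

\begin{def-non}
An element $x$ is \emph{nearly quadratic} if $f(x)$ has rank at most $n^{3/4}$ for some polynomial $f \in \bar{F}[t]$ of degree $2$.
\end{def-non}

Our main result is the following. Here $C_V(x)$ is the fixed space of $x$, and we regard an odd-dimensional orthogonal group in even characteristic as a symplectic group.

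\begin{theorem}\label{t:main1}
There is an absolute constant $n_0$ with the following property. Let $G$ be a finite simple classical group with natural module $V$ of dimension $n \geqs n_0$, and let $x,y \in G$ be elements that are not both nearly quadratic. Then $G = \la x,y^g \ra$ for some $g \in G$ if and only if
\begin{itemize}
\item[{\rm (i)}] $d(x)+d(y) \leqs n$; and
\item[{\rm (ii)}] $\dim C_V(x)+\dim C_V(y)<n$, in the case where $G = \Sp_n(q)$ and $q$ is even.
\end{itemize}
\end{theorem}

\begin{remk}\label{r:main1}
Some comments on Theorem \ref{t:main1} are in order.
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[(a)] The constant $n_0$ is independent of the field. We have not computed it. The elements $x$ and $y$ need not be semisimple, unipotent or of prime order.
\item[(b)] Conditions (i) and (ii) are instances of Scott's inequality \cite{Scott}, and they are necessary for all pairs. So the only pairs that the theorem leaves undecided are nearly quadratic pairs with $d(x)$ and $d(y)$ both within $\frac{1}{2}n^{3/4}$ of $\frac{1}{2}n$. We do not classify these. They include quadratic pairs, which can satisfy (i) and (ii) but never generate, and further exceptions of this kind for orthogonal groups appear in \cite{BGG}.
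\item[(c)] The closest earlier results concern topological generation of algebraic groups. Gerhardt \cite{Ger} obtains a criterion of this form for special linear groups. Burness, Gerhardt and Guralnick \cite{BGG} treat symplectic and orthogonal groups, for elements of prime order modulo the centre. These results allow any number of classes, and they apply to finite groups when the rank is fixed and the field is large. They do not apply over a fixed finite field. For random permutations of given cycle types, see Eberhard and Garzoni \cite{EG}.
\end{itemize}
\end{remk}

The excluded pairs play no role in the domination problem, for which we get a complete answer. Note that $d(x)=1$ precisely when the minimal and characteristic polynomials of $x$ coincide.

\begin{theorem}\label{t:main2}
Let $G$ be a finite simple classical group with natural module $V$ of dimension $n \geqs n_0$ and let $x \in G$. Then $x^G$ is a total dominating set for $\Gamma(G)$ if and only if one of the following holds:
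\begin{itemize}
\item[{\rm (i)}] $G = {\rm L}_n(q)$, ${\rm U}_n(q)$, ${\rm PSp}_n(q)$ with $q$ odd, or $\O_n(q)$ with $nq$ odd, and $d(x)=1$.
\item[{\rm (ii)}] $G = \Sp_n(q)$ with $q$ even, $d(x)=1$ and $C_V(x)=0$.
\item[{\rm (iii)}] $G = {\rm P}\O^{\pm}_n(q)$ with $n$ even, and $d(x) \leqs 2$.
\end{itemize}
\end{theorem}

For instance, outside case (ii), every class of regular unipotent elements is a total dominating set, although such an element lies in a Borel subgroup.

Guralnick and Saxl \cite{GS} bound the number of conjugates of an element that are needed to generate $G$. Taking $x=y$ in Theorem \ref{t:main1} shows when two are enough.

\begin{corol}\label{c:main3}
Let $G$ be as in Theorem \ref{t:main1} and suppose $x \in G$ is not nearly quadratic. Then two conjugates of $x$ generate $G$ if and only if $d(x) \leqs n/2$ and, when $G = \Sp_n(q)$ with $q$ even, $\dim C_V(x)<n/2$.
\end{corol}

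Away from the boundary in (i), almost every pair of conjugates generates.

\begin{theorem}\label{t:main4}
Let $G$ be a finite simple classical group over $\mathbb{F}_q$ with natural module of dimension $n \geqs n_0$. Let $x,y \in G$ and suppose $s = n-d(x)-d(y) \geqs \frac{1}{4}n^{3/4}$. Then $x$ and a random conjugate of $y$ generate $G$ with probability at least $1-q^{-s/3}$.
\end{theorem}

We now outline the proof. We cannot list the maximal overgroups of an arbitrary element, so we estimate fixed points in terms of Jordan forms. A convexity inequality for the dimensions of endomorphism algebras (Lemma \ref{l:filt}) controls all the large invariant subspaces at once, and it leads to Theorem \ref{t:main4} in Section \ref{s:fpr}.

Near the boundary the probability of generation need not be close to $1$, and the usual union bound fails. However, one of the elements, say $y$, then has a dominant eigenvalue. If $n-d(y)$ is not too small, we show in Section \ref{s:large} that the probability of avoiding the obstructions attached to this eigenvalue is far greater than the probability of meeting any other obstruction. If $n-d(y)$ is small, then $y$ is described by a few vectors $w_a$. In Section \ref{s:small} we use character sums to prescribe the inner products $(w_ax^i,w_b)$ freely, and we choose values that are incompatible with every maximal subgroup. These inner products are the analogues of the Markov parameters of a linear system in control theory.

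\section{Methods}\label{s:prel}

Let $F = \mathbb{F}_{q^2}$ in the unitary case and $F = \mathbb{F}_q$ otherwise, and set $Q=|F|$. In the \emph{linear case} the space $V=F^n$ carries the zero form. Otherwise it carries a unitary, symplectic or quadratic form, whose sesquilinear or polar form $(\,,\,)$ is non-degenerate. Let $I$ be the isometry group and $\O = I'$, so that $|I:\O| \leqs 2Q$ and $G = \O/Z(\O)$. Since $\O$ is quasisimple, it suffices to prove our results for $\O$. The \emph{even symplectic case} is $\O=\Sp_n(q)$ with $q$ even.

Groups act on the right, and $k(X)$ is the number of conjugacy classes of $X$. All implied constants are absolute, and $n$ is always assumed to exceed a suitable absolute constant.

\subsection{Jordan forms}

For a finite-dimensional $F[t]$-module $A$ and $\lambda \in \bar{F}$, let $a_{\lambda,i}(A)$ be the number of Jordan blocks of $t$ with eigenvalue $\lambda$ and size at least $i$. Then
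\[
\la A,B \ra := \dim \Hom_{F[t]}(A,B) = \sum_{\lambda,i} a_{\lambda,i}(A)\,a_{\lambda,i}(B),
\]
so we may treat $\la\,,\,\ra$ as a Euclidean inner product. By left exactness, it is subadditive on short exact sequences in each variable.

An element $x \in \GL(V)$ makes $V$ into an $F[t]$-module. The largest of the numbers $a_{\lambda,i}(V)$ is $d(x)$. Let $d'(x)$ be the second largest, counting repetitions, and put
\[
\nu(x) = n-d(x), \qquad \delta(x) = d(x)-d'(x), \qquad e(x) = \la V,V \ra.
\]
The least rank of a quadratic polynomial in $x$ is $n-d(x)-d'(x)$. If $\b$ is an eigenvalue with $d(x)$-dimensional eigenspace, and $t-\b$ has rank $\rho$ on $A$, then
\begin{equation}\label{e:hom}
\la A,V \ra \leqs d(x)\dim A - \delta(x)\rho.
\end{equation}
In particular, $e(x) \leqs d(x)n-\delta(x)\nu(x)$.

Let $\kappa=1$ in the linear case and $\kappa=\frac{1}{2}$ otherwise. The description of centralisers in the classical groups (see \cite{Wall,Hess,LSei}) and the bounds on class numbers in \cite{FG} give
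\begin{equation}\label{e:cent}
|C_I(x)| = Q^{\kappa e(x)+O(n)} \;\; (x \in I), \qquad k(I) \leqs Q^{O(n)}.
\end{equation}
The same estimates hold for $\O$.

\begin{lem}\label{l:filt}
Suppose $V$ has an $x$-invariant filtration with factors $A_i$ of dimension $p_in$, where $p_i \leqs 1-\eta$ for all $i$ and $\eta>0$. Set $P = \sum_i p_i^2$ and $d=d(x)$. Then
\[
e(x) - \sum_i \la A_i,A_i \ra \leqs dn(1-P) - \eta^2(dn-e(x)).
\]
\end{lem}

\begin{proof}
Write $e=e(x)$ and $h_i = \la A_i,V\ra$. Then $h_i \leqs dp_in$ by \eqref{e:hom}, and $\sum_i h_i \geqs e$ by subadditivity. The squared length of $A_i-p_iV$ is non-negative, so $\la A_i,A_i\ra \geqs 2p_ih_i-p_i^2e$. Put $c_i = 1+P-2p_i$, and note that $c_i \geqs (1-p_i)^2 \geqs \eta^2$ and $\sum_i c_ip_i = 1-P$. The left-hand side is therefore at most
\begin{align*}
(1+P)e-2\sum_i p_ih_i & = dn(1-P) - \sum_i c_i(dp_in-h_i) - (1+P)\Big(\sum_i h_i-e\Big) \\
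& \leqs dn(1-P)-\eta^2(dn-e). \qedhere
\end{align*}
\end{proof}

We also need a lower bound on centralisers that covers outer elements.

\begin{lem}\label{l:cent}
Let $B$ be a non-degenerate bilinear form on an $l$-dimensional space $U$ over $\bar{F}$ and let $h \in \GL(U)$. Assume that either
\begin{itemize}
\item[{\rm (i)}] $B$ is symplectic, or is the polar form of a quadratic form, and $h$ is a similarity of this symplectic or quadratic form; or
\item[{\rm (ii)}] $B(v,u) = B(u,vh)$ for all $u,v \in U$.
\end{itemize}
Then the isometries commuting with $h$ form a group of dimension at least $\frac{1}{2}e(h)-2l$.
\end{lem}

\begin{proof}
In both cases $h$ multiplies $B$ by a scalar $c$. The bilinear forms that $h$ multiplies by $c$ make up a space of dimension $e(h)$. Decomposing $U$ into Jordan blocks writes this space as $\bigoplus_{i,j}\mathcal{B}_{ij}$, where $\dim \mathcal{B}_{ij} = \dim \mathcal{B}_{ji}$ and $\sum_i \dim \mathcal{B}_{ii} \leqs l$. Each form in the $C_{\GL(U)}(h)$-orbit of $B$ obeys the same symmetry rule as $B$, so it is determined by its components with $i \leqs j$. Hence the orbit has dimension at most $\frac{1}{2}(e(h)+l)$. A quadratic form is determined by its polar form and $l$ further values. Since $\dim C_{\GL(U)}(h)=e(h)$, the result follows.
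\end{proof}

\subsection{Forms}

In the linear case let $\Vn = V \oplus V^*$, with the natural pairing between the summands. Here it is understood that subspaces have the form $A \oplus B$, with $A \leqs V$ and $B \leqs V^*$, and that linear maps respect this decomposition. In all other cases let $\Vn=V$.

Let $Z$ be a space with a possibly degenerate form of the same kind as the form on $\Vn$. Write $\rad Z$ for the radical of $(\,,\,)$ and put
\[
r(Z) = \dim \Vn - \dim Z - \dim \rad Z.
\]
Let $Q^{\tau(Z)}$ be the number of forms of this kind on the vector space $Z$. Thus $\tau(A \oplus B) = \dim A \dim B$ in the linear case. In the unitary, symplectic and orthogonal cases, $\tau(Z)$ is $j^2/2$, $j(j-1)/2$ and $j(j+1)/2$ respectively, where $j = \dim Z$.

\begin{lem}\label{l:count}
The following hold.
\begin{itemize}
\item[{\rm (i)}] If $r(Z) \geqs 10$, then $I$ is transitive on the isometric injections $Z \to \Vn$. Their number is $Q^{n\dim Z-\tau(Z)}$, up to a bounded factor in either direction.
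\item[{\rm (ii)}] Let $U,E \leqs V$ with $\dim U=j$. Outside the linear case, assume that the form on $E$ has rank at least $2j+10$. Then there are $O(Q^{j\dim E-\tau(U)})$ isometric linear maps $U \to E$.
\end{itemize}
\end{lem}

\begin{proof}
Transitivity is Witt's lemma. In the linear case, (i) follows by choosing the image of $A$ and then that of $B$, and (ii) is trivial.

Otherwise write $Z = Z_0 \perp \rad Z$. The number of embeddings of $Z_0$ is a ratio of orders of isometry groups, and it has the required size. Now choose the images of a basis of $\rad Z$ one at a time, using a basis with at most one non-singular vector, which comes last. Each step counts vectors of a given norm in a non-degenerate space of some dimension $l \geqs 10$, with relative error $O(Q^{1-l/2})$. As $l$ decreases at each step, the errors contribute a bounded factor.

For (ii), write $E = E_0 \perp \rad E$ and fix the component of the map in $\rad E$. By (i), the possible maps to $E_0$ with $k$-dimensional kernel number $O(Q^{j\dim E_0-\tau(U)-k(\dim E_0-2j)})$. Now sum over $k$.
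\end{proof}

In the even symplectic case, let $\Qu$ be the set of the $Q^n$ quadratic forms with polar form $(\,,\,)$. The next lemma is well known.

\begin{lem}\label{l:quad}
In the even symplectic case, let $x \in \O$. The rule $\vartheta_x(vx-v) = (v,vx)$ defines a quadratic form on $[V,x]$, and $x$ preserves $\vartheta \in \Qu$ if and only if $\vartheta$ extends $\vartheta_x$. Such a form $\vartheta$ exists, and the $x$-invariant members of $\Qu$ are then the forms $\vartheta+(\,\cdot\,,v)^2$ with $v \in C_V(x)$.
\end{lem}

\begin{proof}
The rule is well defined since $C_V(x) = [V,x]^{\perp}$. The polar form of $\vartheta_x$ is the restriction of $(\,,\,)$, so $\vartheta_x$ extends to a member of $\Qu$. The remaining claims follow from the identity $\vartheta(vx) = \vartheta(v)+\vartheta(vx-v)+(v,vx)$ and the fact that two members of $\Qu$ differ by the square of a linear functional.
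\end{proof}

\subsection{Maximal subgroups}

By Aschbacher's theorem \cite{Asch}, each maximal subgroup of $\O$ belongs to one of the geometric collections $\C_1,\ldots,\C_8$, or to the collection $\mathcal{S}$ of irreducible almost quasisimple subgroups. We follow the conventions of \cite{KL} and use three further results.
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[(M1)] There are at most $Q^{O(n)}$ conjugacy classes of maximal subgroups. (A much stronger bound is proved in \cite{GLT}.)
\item[(M2)] The members of $\C_6 \cup \C_7 \cup \mathcal{S}$ have order at most $Q^{O(n\log n)}$ (see \cite[Chapter 4]{KL} and \cite{Lie}).
\item[(M3)] If a member of $\C_6 \cup \C_7 \cup \mathcal{S}$ contains a non-scalar element $y$ with $\nu(y)<\frac{1}{2}\sqrt{n}$, then modulo scalars it is an alternating or symmetric group of degree $n+1$ or $n+2$, and $V$ is the fully deleted permutation module.
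\end{itemize}
For $\mathcal{S}$, statement (M3) is \cite[Theorem 7.1]{GS}. For the other two collections it follows from the inequalities
\begin{equation}\label{e:tens}
\nu([y,h]) \leqs 2\nu(y), \qquad \nu(y_1 \otimes y_2) \geqs \nu(y_1)\dim V_2 \quad (y_i \in \GL(V_i)).
\end{equation}
Indeed, $y$ or a commutator $[y,h]$ is a non-central element of the normal subgroup of symplectic type (for $\C_6$) or of the base group (for $\C_7$). Such elements have $\nu \geqs n/2$ and $\nu \geqs \sqrt{n}$, respectively.

Finally, suppose a subgroup of $\O$ is reducible on $V$. By considering a minimal invariant subspace and its perpendicular space, we find an invariant subspace $U$ of $\Vn$ with $0<\dim U \leqs n/2$. In the linear case we may take $U$ inside $V$ or $V^*$. Otherwise we may assume that $U$ is non-degenerate, totally singular or $1$-dimensional. We call subspaces of these kinds \emph{standard}. In the linear case, each estimate below for subspaces of $V$ applies equally to $V^*$.

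\section{Fixed point estimates}\label{s:fpr}

Fix $x,y \in \O$ and let $y'$ be a uniformly random $\O$-conjugate of $y$. Put
\[
s = n-d(x)-d(y), \qquad m = n^2-e(x)-e(y),
\]
and assume $s \geqs 0$. By \eqref{e:hom},
\begin{equation}\label{e:m}
m \geqs sn+\delta(y)\nu(y).
\end{equation}
If $\O$ is transitive on a set $X$, then $x$ and $y'$ have a common fixed point with probability at most $\fix(x)\fix(y)/|X|$. In this section $N$ denotes a quantity of size $Q^{O(n\log n)}$, which may change from line to line.

\subsection{Large subspaces}

\begin{prop}\label{p:large}
For $2 \leqs j \leqs n/2$, the probability that $x$ and $y'$ preserve a common standard subspace of dimension $j$ is at most $NQ^{-(j/n)^2m/4}$.
\end{prop}

\begin{proof}
There are boundedly many $\O$-orbits of such subspaces. Let $X$ be one of them and take $U \in X$. We attach to $U$ a filtration of $V$. Its factors are $U,V/U$ if $U$ is non-degenerate or we are in the linear case, and $U,U^{\perp}/U,V/U^{\perp}$ otherwise. Let $P$ be as in Lemma \ref{l:filt}, and let $\Phi(x)$ be the maximum of $e(x)-\sum_i\la A_i,A_i\ra$ over the filtrations coming from fixed points of $x$. We claim that
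\begin{equation}\label{e:claim}
\fix(x) \leqs NQ^{\kappa'\Phi(x)}, \qquad |X| \geqs N^{-1}Q^{\kappa'n^2(1-P)},
\end{equation}
where $\kappa'=\kappa$ if $U$ is non-degenerate and $\kappa'=\kappa/2$ otherwise. The second inequality follows from the order formulae.

If $U$ is non-degenerate, with stabiliser $L$, then $\fix(x) = \sum_c |C_\O(x)|/|C_L(c)|$, where $c$ runs over representatives of the $L$-classes in $x^{\O} \cap L$. Now apply \eqref{e:cent}.

Otherwise the stabiliser is parabolic. Let $L$ be a Levi factor, let $c \in L$, and let $\fix_c(x)$ count the fixed points at which the image of $x$ in $L$ lies in $c^L$. Writing $R$ for Harish-Chandra induction, we have
\[
\fix_c(x) = \frac{1}{|C_L(c)|}\sum_{\psi \in {\rm Irr}(L)} \overline{\psi(c)}\,(R\psi)(x).
\]
Each $R\psi$ is part of a character induced from a cuspidal character, so its squared norm is at most the order of the Weyl group (see \cite[Chapter 9]{Car}). Therefore $|(R\psi)(x)| \leqs N|C_\O(x)|^{1/2}$. Also $|\psi(c)| \leqs |C_L(c)|^{1/2}$ and $k(L) \leqs N$, whence
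\[
\fix_c(x) \leqs N\big(|C_\O(x)|/|C_L(c)|\big)^{1/2}.
\]
(This is a counting version of the dimension estimate in \cite[Proposition 1.2]{Lus}.) Outside the linear case, $V/U^{\perp}$ is dual to $U$, so these two factors have endomorphism algebras of equal dimension. Thus in all cases $|C_L(c)| = Q^{\kappa\sum_i\la A_i,A_i\ra+O(n)}$ by \eqref{e:cent}. Summing over $c$ proves \eqref{e:claim}.

Apply Lemma \ref{l:filt} to $x$ and $y$ with $\eta=j/n$. Since $1-P \geqs \eta \geqs \eta^2$, we get
\[
\Phi(x)+\Phi(y) \leqs (n-s)n(1-P)-\eta^2(m-sn) \leqs n^2(1-P)-\eta^2m.
\]
The result follows from \eqref{e:claim}, as $\kappa' \geqs \frac{1}{4}$.
\end{proof}

\subsection{Irreducible subgroups}

\begin{prop}\label{p:irr}
The probability that $\la x,y' \ra$ lies in an irreducible maximal subgroup of $\O$, other than the stabiliser of a member of $\Qu$ in the even symplectic case, is at most $NQ^{-m/4}$.
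\end{prop}

\begin{proof}
Let $M$ be such a subgroup. We will find $\a \in [0,\frac{1}{2}]$ such that
\begin{equation}\label{e:alpha}
|M| \leqs N|\O|^{\a}, \qquad k(M) \leqs N, \qquad |C_M(h)| \geqs N^{-1}|C_\O(h)|^{\a} \;\; \mbox{for all $h \in M$.}
\end{equation}
Given this, $x$ fixes at most $N|C_\O(x)|^{1-\a}$ cosets of $M$, and similarly for $y$. By \eqref{e:cent}, the conjugates of $M$ contribute at most
\[
N\big(|C_\O(x)||C_\O(y)|/|\O|\big)^{1-\a} \leqs NQ^{-\kappa m/2}
\]
to the probability, and (M1) completes the proof.

By (M2), we can take $\a=0$ if $M \in \C_6 \cup \C_7 \cup \mathcal{S}$. In the other cases we use the structure of $M$ given in \cite[Chapter 4]{KL}. The group $M$ normalises a connected reductive subgroup $\mathbf{M}$ of $\GL(\bar{V})$. There is a Frobenius map $\sigma$ of $\mathbf{M}$, defining an $\mathbb{F}_{q_0}$-structure and commuting with the action of $M$, such that $M \cap \mathbf{M}_{\sigma}$ has index at most $N$ in both $M$ and $\mathbf{M}_{\sigma}$. In particular $k(M) \leqs N$.

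A connected group over $\mathbb{F}_{q_0}$ of dimension $l$ and rank at most $n$ has at least $2^{-n}q_0^l$ rational points, so it remains to bound $\dim C_{\mathbf{M}}(h)$. Let $\epsilon=1$ in the linear and unitary cases and $\epsilon=\frac{1}{2}$ otherwise, so that $|C_\O(h)| = q^{\epsilon e(h)+O(n)}$. There are five possibilities, with $q_0=q$ in the first four. In each, the first inequality in \eqref{e:alpha} is immediate from the order formulae.

(a) \emph{$\mathbf{M}$ is a product of $t \geqs 2$ classical groups of the same type as $\O$, acting on the summands of a decomposition $\bar{V} = V_1 \oplus \cdots \oplus V_t$ preserved by $M$.} Take $\a=1/t$. For each cycle $c$ of $h$ on the summands, let $l_c$ be its length and let $e_c$ be the value of $e$ for $h^{l_c}$ on one summand in $c$. By Frobenius reciprocity, the value of $e$ for $h$ on the sum of the summands in $c$ is $l_ce_c$. The triangle and Cauchy--Schwarz inequalities give
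\[
e(h) \leqs \Big(\sum_c \sqrt{l_ce_c}\Big)^2 \leqs t\sum_c e_c.
\]
By Lemma \ref{l:cent}(i), $\dim C_{\mathbf{M}}(h) \geqs \epsilon\sum_c e_c-O(n) \geqs \a\epsilon e(h)-O(n)$.

(b) \emph{$\O$ is symplectic or orthogonal, and $\mathbf{M} = \GL_{n/2}$ preserves complementary totally singular subspaces $V_1$ and $V_2$.} Take $\a=\frac{1}{2}$. If $h$ fixes $V_1$, then $\dim C_{\mathbf{M}}(h) = e(h|_{V_1}) \geqs e(h)/4$. Otherwise $e(h) = 2e(h^2|_{V_1})$, and $C_{\mathbf{M}}(h)$ is the isometry group of the form $B(u,v)=(u,vh)$ on $V_1$. This form satisfies $B(v,u) = \pm B(u,vh^{-2})$, so $\dim C_{\mathbf{M}}(h) \geqs e(h)/4-O(n)$ by Lemma \ref{l:cent}(ii).

(c) \emph{$V = V_1 \otimes V_2$ with $2 \leqs a = \dim V_1 \leqs \dim V_2$, and $\mathbf{M}$ is the classical group on the second factor.} Take $\a=1/a^2$. If $h = h_1 \otimes h_2$, then $\bar{V}$ has a filtration with $a$ factors, on each of which $h$ acts as a scalar multiple of $h_2$. Hence $e(h) \leqs a^2e(h_2)$, and Lemma \ref{l:cent}(i) gives $\dim C_{\mathbf{M}}(h) \geqs \a\epsilon e(h)-O(n)$.

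(d) \emph{$\O$ is linear or unitary, and $\mathbf{M} = \Sp_n$ or ${\rm SO}_n$.} Take $\a=\frac{1}{2}$ and apply Lemma \ref{l:cent}(i).

(e) \emph{$\mathbf{M}$ is the ambient algebraic group of $\O$ and $q = q_0^t$ with $t \geqs 2$.} Take $\a=1/t$, noting that $\dim C_{\mathbf{M}}(h) \geqs \epsilon e(h)-O(n)$ by Lemma \ref{l:cent}(i).

Cases (a) and (b) cover $\C_2 \cup \C_3$, case (c) covers $\C_4$, and cases (d) and (e) cover the relevant members of $\C_5 \cup \C_8$.
\end{proof}

\subsection{Small subspaces}

There are at most $Q^j$ conjugacy classes in $\GL_j(F)$. So by \eqref{e:hom},
\begin{equation}\label{e:inv}
\mbox{$V$ has at most $Q^{j+jd(x)}$ subspaces of dimension $j$ that are $x$-invariant.}
\end{equation}
Let $U \leqs V$ have dimension $j \leqs n/20$, and let $A$ denote $U$ equipped with a given linear operator. For a random $g \in I$, Lemma \ref{l:count}(i) shows that the probability that $y^g$ preserves $U$ and induces this operator is
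\begin{equation}\label{e:emb}
O\big(Q^{\tau(U)-jn}\big) \cdot |\{\mbox{isometric maps in $\Hom_{F[t]}(A,V)$}\}|,
\end{equation}
where $t$ acts on $V$ as $y$.

\begin{proof}[Proof of Theorem \ref{t:main4}]
There are $Q^{j^2}$ operators on $U$, and $\tau(U) \leqs j^2$. By \eqref{e:hom}, \eqref{e:inv} and \eqref{e:emb}, the probability that $x$ and $y'$ share an invariant subspace of dimension $j \leqs s/20$ is $O(Q^{1-j(s-2j-1)})$. Here the extra factor $Q$ allows for $|I:\O|$. The sum over these $j$ is at most $Q^{-s/2}$.

By \eqref{e:m}, we have $(s/n)^2m \geqs s^3/n \geqs n^{5/4}/64$. So Propositions \ref{p:large} and \ref{p:irr} bound by $Q^{-n}$ the contributions of the remaining standard subspaces and of the irreducible subgroups considered there.

In the even symplectic case, both $\O$-orbits on $\Qu$ have size at least $Q^n/4$. By Lemma \ref{l:quad}, a common invariant quadratic form has probability at most $4Q^{-s}$. The total is less than $q^{-s/3}$.
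\end{proof}

\section{Elements with a dominant eigenvalue}\label{s:large}

In this section and the next, we assume that $x,y \in \O$ satisfy conditions (i) and (ii) of Theorem \ref{t:main1} and that
\begin{equation}\label{e:dom}
\delta := \delta(y) \geqs \tfrac{1}{4}n^{3/4}.
\end{equation}
Put $\nu=\nu(y)$, so that $1 \leqs d(x) \leqs \nu$.

There is a unique eigenvalue $\b$ of $y$ whose eigenspace has dimension $d(y)$. By uniqueness, $\b \in F$, and outside the linear case $\b$ is self-dual. In the even symplectic case this means that $\b=1$, so (ii) reads $\dim C_V(x) \leqs \nu-1$.

Let $E = \ker(y-\b) \leqs V$. Let $W = V(y-\b)$, except in the linear case, where we put $W = V(y-\b) \oplus V^*(y-\b^{-1})$. Then
\[
W^{\perp} \cap V = E, \qquad \dim (W \cap E) \leqs d'(y), \qquad r(W) \geqs \delta,
\]
and outside the linear case the form on $E$ has rank at least $\delta$. The element $y$ acts as a scalar on a direct summand of dimension at least $\delta$, which is non-degenerate outside the linear case. Hence $I = C_I(y)\O$, and we may take $y'=y^g$ with $g$ uniformly random in $I$.

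We say that $y^g$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] no non-zero $x$-invariant subspace of $\Vn$ is perpendicular to $W^g$; and
\item[(A2)] in the even symplectic case, $x$ and $y^g$ preserve no common member of $\Qu$.
\end{itemize}
The other small invariant subspaces are very unlikely.

\begin{lem}\label{l:small}
With probability at least $1-Q^{-\delta/2}$, every subspace of $V$ of dimension at most $\delta/20$ that is invariant under $x$ and $y^g$ lies in $E^g$.
\end{lem}

\begin{proof}
Let $\dim U = j \leqs \delta/20$ and let $A$ be a module structure on $U$ for which $t-\b$ has rank $\rho \geqs 1$. There are at most $Q^{2\rho j}$ such structures. The Jordan form gives $A = A_1 \oplus A_0$, where $\dim A_1 \leqs 2\rho$ and $t=\b$ on $A_0$. An isometric homomorphism $A \to V$ maps $A_0$ isometrically into $E$. By Lemma \ref{l:count}(ii), there are $O(Q^{\la A,V\ra-\tau(A_0)})$ of them.

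Now $\tau(U)-\tau(A_0) \leqs 2\rho j$. So by \eqref{e:hom} and \eqref{e:emb}, the probability that $y^g$ preserves $U$, with $y^g-\b$ of rank $\rho$ on $U$, is $O(Q^{-j\nu-\rho(\delta-4j)})$. Sum over $\rho$ and apply \eqref{e:inv}, with $d(x) \leqs \nu$. This gives $O(Q^{5j-\delta})$ for each $j$, and the result follows.
\end{proof}

For the rest of this section assume $\nu \geqs n^{1/10}$. If $\nu \leqs n/4$, then $\delta \geqs n-2\nu \geqs n/2$. If $\nu>n/4$, then we can use \eqref{e:dom}. In both cases, \eqref{e:m} yields
\begin{equation}\label{e:big}
\delta\nu \geqs \tfrac{1}{2}n^{11/10}, \qquad (\delta/n)^2m \geqs \tfrac{1}{8}n^{11/10}.
\end{equation}

\begin{prop}\label{p:adm}
If $\nu \geqs n^{1/10}$, then $y^g$ is admissible with probability at least $Q^{-\delta/4}$.
\end{prop}

\begin{proof}
Let $K$ be a large absolute constant. The implied constants below do not depend on $K$. Write $W = W_1 \oplus W_2$, where $W_2$ has dimension $K$ (in the linear case, dimension $K$ in each of $V$ and $V^*$). We reveal the restriction of $g$ to $W_1$ first, and then its restriction to $W_2$.

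\smallskip
\emph{Step 1.} Put $E_1 = (W_1^g)^{\perp}$. For a monic irreducible $f \in F[t]$, let $F_f = F[t]/(f)$ and let $d_f \leqs \nu$ be the $F_f$-dimension of the kernel of $f(x)$ on $V$. Let $S_f$ be the largest $x$-invariant subspace of $E_1 \cap \ker f(x)$, and set $S = \bigoplus_f S_f$. We claim that the following hold with probability at least $\frac{1}{2}$:
\begin{itemize}
\item[(a)] $S_f=0$ whenever $d_f \leqs \nu/2$.
\item[(b)] $\dim_{F_f}S_f \leqs K$ for all $f$, and $\dim S_{t-1} \leqs K-1$ in the even symplectic case.
\item[(c)] $S \cap W_1^g=0$.
\end{itemize}
In the linear case the claim is made separately for the components in $V$ and $V^*$, and we give the argument for $V$. By Lemma \ref{l:count}, a fixed subspace $U \leqs V$ of dimension $j \leqs \delta/20$ lies in $E_1$ with probability
\begin{equation}\label{e:perp}
O(Q^{-j(\nu-K)}).
\end{equation}

Suppose $0<d_f \leqs \nu/2$. The kernel of $f(x)$ has at most $Q^{d_f\deg f} \leqs Q^n$ minimal submodules. If $\deg f \leqs \delta/20$, then \eqref{e:perp} shows that $S_f \ne 0$ with probability $O(Q^{-\nu/3})$. Otherwise we apply \eqref{e:perp} to a subspace of dimension $\lfloor \delta/20 \rfloor$ in each minimal submodule, and obtain $O(Q^{n-\delta\nu/25})$. There are at most $n$ such polynomials, so (a) fails with probability $o(1)$ by \eqref{e:big}.

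The polynomials with $d_f>\nu/2$ have total degree at most $2n/\nu = o(\delta)$. For such an $f$ and $k \leqs K+1$, the kernel of $f(x)$ has at most $4Q^{k(d_f-k)\deg f}$ submodules of $F_f$-dimension $k$. By \eqref{e:perp}, one of them lies in $E_1$ with probability
\[
O\big(Q^{k(d_f-k-\nu+K)\deg f}\big).
\]
For $k=K+1$ this is $O(Q^{-(K+1)\deg f})$, and the sum over $f$ is $O(2^{-K})$. In the even symplectic case $d_{t-1} \leqs \nu-1$, so taking $f=t-1$ and $k=K$ gives $O(2^{-K})$ too.

If (a) and (b) hold, then $\dim S \leqs 4Kn/\nu$, and a failure of (c) gives a vector $v \in W_1^g$ generating a submodule $U \leqs E_1$ of dimension $j$, where $1 \leqs j \leqs 4Kn/\nu$. At most $Q^{j+j\nu}$ vectors in $V$ generate a $j$-dimensional submodule. The subspace $W_1^g \cap E_1 \cap V$ has codimension at least $\delta$ in $E_1 \cap V$. We count the possible images of $v$ under $g^{-1}$ directly, and apply Lemma \ref{l:count}(ii) to a complement of $\la v \ra$ in $U$. This shows that a given $v$ occurs with probability $O(Q^{-j(\nu-K)-\delta+j})$. The total is $O(\sum_j Q^{(K+2)j-\delta}) = o(1)$. So the claim holds if $K$ is large enough.

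\smallskip
\emph{Step 2.} Fix the restriction of $g$ to $W_1$ so that (a)--(c) hold. By (b), the dual of the semisimple module $S$ is generated by $K$ elements (for each component, in the linear case). We can therefore choose a pairing between $S$ and $W_2$ for which no non-zero submodule of $S$ is perpendicular to $W_2$. Suppose $g$ \emph{realises} this pairing, in the sense that it agrees with $(v,wg)$ for $v \in S$ and $w \in W_2$. Then (A1) holds, since any minimal submodule perpendicular to $W^g$ lies in $S$.

Give the space $Z = W_1^g \oplus S \oplus W_2$ the form determined by the form on $W_1^g \oplus S \leqs \Vn$, the form on $W$, and our chosen pairing. Then $r(Z) \geqs \delta-2\dim S \geqs 10$. Apply Lemma \ref{l:count}(i) to $Z$ and $W_1^g \oplus S$, and also to $W$ and $W_1$. We find that the proportion of the extensions of $g|_{W_1}$ to $W$ that realise the pairing is at least a positive constant times $Q^{-K\dim S}$.

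It remains to arrange (A2) in the even symplectic case. Transport $\vartheta_y$ to $W^g$ using $g$. By Lemma \ref{l:quad}, there is nothing to do unless some $x$-invariant $\vartheta \in \Qu$ agrees with $\vartheta_y$ on $W_1^g$. In that case, the forms with this property are $\vartheta+(\,\cdot\,,v)^2$ with $v \in S_{t-1}$. By (b), we can choose the pairing so that some non-zero $w \in W_2$ is perpendicular to $S_{t-1}$. Extend the restriction of $\vartheta$ to $W_1^g \oplus S$ to a quadratic form on $Z$, with the given polar form, whose value at $w$ differs from $\vartheta_y(w)$. Now count embeddings of $Z$ in the orthogonal space $(V,\vartheta)$. This costs a further factor of $Q^{-K}$, up to a constant. For these embeddings, each of the forms above takes the value $\vartheta(wg) \ne \vartheta_y(w)$ at $wg$, so (A2) holds.

Thus $y^g$ is admissible with probability at least a positive constant times $Q^{-K(4Kn/\nu+1)}$. This exceeds $Q^{-\delta/4}$ by \eqref{e:big}.
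\end{proof}

\begin{prop}\label{p:case1}
If $\nu \geqs n^{1/10}$, then $\O = \la x,y^g\ra$ for some $g \in \O$.
\end{prop}

\begin{proof}
If $y^g$ is admissible and $\la x,y^g\ra \ne \O$, then the conclusion of Lemma \ref{l:small} fails (for $V$, or for $V^*$ in the linear case), or the event in Proposition \ref{p:large} occurs for some $j>\delta/20$, or the event in Proposition \ref{p:irr} occurs. By \eqref{e:big}, these events have total probability at most $2Q^{-\delta/2}+Q^{-n}$. This is less than $Q^{-\delta/4}$, so the result follows from Proposition \ref{p:adm}.
\end{proof}

\section{Elements of small support}\label{s:small}

We keep the notation of Section \ref{s:large}, but we now assume $\nu<n^{1/10}$. Write $y = \b(1+z)$, where
\begin{equation}\label{e:z}
vz = \sum_{a,b=1}^{\nu} \varphi_a(v)\,c_{ab}\,w_b.
\end{equation}
Here the $w_b$ form a basis of $V(y-\b)$, the $\varphi_a$ form a basis of the annihilator of $E$, and the matrix $(c_{ab})$ is invertible. Outside the linear case we take $\varphi_a = (\,\cdot\,,w_a)$.

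A \emph{frame} is an arbitrary tuple $\mathbf{w} = (w_1,\ldots,w_{\nu})$ in $V$. In the linear case it also includes an arbitrary tuple $(\varphi_1,\ldots,\varphi_{\nu})$ in $V^*$, and otherwise we put $\varphi_a = (\,\cdot\,,w_a)$ as before. Its \emph{Gram data} are the values $\varphi_b(w_a)$, together with the values of the quadratic form on the $w_a$ in the orthogonal case. By Witt's lemma, a linearly independent frame with the same Gram data as the original one defines a conjugate $y_{\mathbf{w}}$ of $y$ via \eqref{e:z}. We call a frame \emph{generating} if its entries generate $\Vn$ as a module for $x$. This is equivalent to (A1).

Let $R = \lfloor \sqrt{n} \rfloor$. Put $J = \{\pm 1,\ldots,\pm R\}$ in the linear case and $J = \{1,\ldots,R\}$ otherwise. For $i \in J$ define the $\nu \times \nu$ matrix
\[
T_i(\mathbf{w}) = \big(\varphi_b(w_ax^i)\big)_{a,b}.
\]

\subsection{Prescribing the matrices}

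\begin{prop}\label{p:pres}
Let $(T_i)_{i \in J}$ be any sequence of $\nu \times \nu$ matrices over $F$. There is a generating frame $\mathbf{w}$ with the Gram data of $y$ such that $T_i(\mathbf{w})=T_i$ for all $i \in J$. In the even symplectic case, $\mathbf{w}$ can be chosen so that $y_{\mathbf{w}}$ satisfies {\rm (A2)} whenever $\mathbf{w}$ is linearly independent.
\end{prop}

\begin{proof}
Let $\Theta(\mathbf{w})$ record the Gram data and the matrices $T_i(\mathbf{w})$. In the even symplectic case, fix an $x$-invariant $\vartheta \in \Qu$ and let $\Theta$ record the values $\vartheta(w_a)$ as well. We regard $\Theta$ as a map to the additive group $\mathcal{T}$ of all forms of the relevant kind and all sequences of matrices, so $|\mathcal{T}| \leqs Q^{(2R+1)\nu^2}$.

Let $D_1 = \Vn(x-1)$. Since $d(x) \leqs \nu$, we can fix a frame $\mathbf{w}_0$ whose entries span $\Vn/D_1$. In the even symplectic case $\dim V/D_1 \leqs \nu-1$, so we can take the last entry of $\mathbf{w}_0$ to be zero. Let $\mathcal{G}$ be the set of generating frames congruent to $\mathbf{w}_0$ modulo $D_1$.

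We will show that $\Theta(\mathcal{G}) = \mathcal{T}$. This suffices. Indeed, in the even symplectic case every frame in $\mathcal{G}$ has $w_{\nu} \in [V,x]$, so all the $x$-invariant members of $\Qu$ agree with $\vartheta$ at $w_{\nu}$. We obtain (A2) by prescribing a value of $\vartheta(w_{\nu})$ other than the one required by $\vartheta_y$.

Let $f$ run over the irreducible divisors of the characteristic polynomial of $x$ on $V$ (and, separately, on $V^*$ in the linear case), and define $d_f \leqs \nu$ as before. Splitting the sum according to whether $Q^{\deg f} \leqs n$ gives
\begin{equation}\label{e:sumf}
\sum_f Q^{-\frac{1}{2}\deg f} = O(\sqrt{n}).
\end{equation}
Hence the proportion of frames that lie in $\mathcal{G}$ is at least
\begin{equation}\label{e:main}
Q^{-2\nu^2}\prod_{f \ne t-1}\,\prod_{i=0}^{d_f-1}\big(1-Q^{(i-\nu)\deg f}\big) \geqs Q^{-O(\sqrt{n})}.
\end{equation}

Let $p$ be the characteristic and let $\psi$ be a non-trivial character of $\mathcal{T}$. Then $\psi(\Theta(\mathbf{w})) = \exp(2\pi i\,\xi(\mathbf{w})/p)$, where $\xi$ is a quadratic form on the $\mathbb{F}_p$-space of frames. Between the entries in positions $a$ and $b$, the polar form of $\xi$ is
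\[
(u,v) \mapsto {\rm Tr}_{F/\mathbb{F}_p}\big(u\,f_{ab}(x),v\big),
\]
where $f_{ab}$ is a Laurent polynomial with exponents in $[-R,R]$. (In the linear case, $u$ occupies the position of $w_a$ and $v$ that of $\varphi_b$.) For $i \in J$, the coefficient of $t^i$ in $f_{ab}$ is the coefficient with which $\psi$ tests the $(a,b)$ entry of $T_i$. The constant terms record in the same way the restriction of $\psi$ to the remaining data. So some $f_{ab}$ is non-zero, and then $f_{ab}(x)$ has rank at least $n-2R\nu$.

Now use M\"obius inversion in the lattice of submodules. The indicator function of $\mathcal{G}$ is $\sum_D \mu(D)\mathbf{1}_{X_D}$, where $D$ runs over the submodules for which $\Vn/D$ is semisimple with no trivial composition factor, and $X_D$ is the set of frames in $D$ congruent to $\mathbf{w}_0$ modulo $D_1$. Let $c=c(D)$ be the codimension of $D$. Then $X_D$ is a coset of the space of frames in $D \cap D_1$, and it has density at most $Q^{-\nu c}$. On that space, the radical of the polar form of $\xi$ has index at least $Q^l$, where $l = n-2R\nu-2c-4\nu$. By the standard estimate for quadratic Gauss sums, the mean of $\psi \circ \Theta$ on $X_D$ has modulus at most $\min\{1,Q^{-l/2}\} \leqs Q^{-l/4}$. Averaging over all frames, we obtain
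\[
\big|\mathbb{E}\big(\mathbf{1}_{\mathcal{G}} \cdot \psi \circ \Theta\big)\big| \leqs Q^{-n/4+R\nu/2+\nu}\sum_D |\mu(D)|\,Q^{-(\nu-1/2)c(D)}.
\]
By the $q$-binomial theorem, the last sum equals
\[
\prod_{f \ne t-1}\,\prod_{i=0}^{d_f-1}\big(1+Q^{(i-\nu+1/2)\deg f}\big),
\]
which is $Q^{O(\sqrt{n})}$ by \eqref{e:sumf}. So the expectation has modulus at most $Q^{-n/5}$.

By \eqref{e:main} and Fourier inversion, each fibre of $\Theta$ meets $\mathcal{G}$ in a set of density at least
\[
|\mathcal{T}|^{-1}Q^{-O(\sqrt{n})}-Q^{-n/5} \geqs Q^{-O(n^{7/10})}-Q^{-n/5}>0. \qedhere
\]
\end{proof}

\subsection{Avoiding the maximal subgroups}

\begin{prop}\label{p:case2}
If $\nu<n^{1/10}$, then $\O = \la x,y^g\ra$ for some $g \in \O$.
\end{prop}

\begin{proof}
Call a sequence $(T_i)_{i \in J}$ \emph{full} if, for each $t \in \{2,\ldots,n\}$, the $T_i$ with $1 \leqs i \leqs R$ and $t \nmid i$ span the space of all $\nu \times \nu$ matrices. The proportion of sequences that are not full is $O(nQ^{\nu^2-R/2}) = o(1)$.

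Given a full sequence, choose $\mathbf{w}$ as in Proposition \ref{p:pres}. Fullness forces $\mathbf{w}$ to be linearly independent, so $y_{\mathbf{w}}$ is an admissible conjugate of $y$. We rename it $y$ and put $H = \la x,y\ra$. It suffices to show that $H \ne \O$ for only a proportion $o(1)$ of the $Q^{|J|\nu^2} \geqs Q^R$ sequences.

First, $H$ is absolutely irreducible. Let $U \ne 0$ be an $H$-invariant subspace of $\bar{V}$. By (A1), $Uz \ne 0$, so $U$ contains a non-zero $w \in \bar{V}z$. By fullness, the vectors $wx^iz$ span $\bar{V}z$. Hence $U$ contains all the $w_a$, and $U = \bar{V}$ because the frame is generating.

Suppose $H$ lies in a maximal subgroup $M$. We consider the possibilities in turn. We will use the fact that $(T_i)$ is determined by the $\GL(V)$-conjugacy class of the pair $(x,y)$ and the bases $(w_a)$ and $(\varphi_a)$, for which there are at most $Q^{2\nu^2}$ choices.

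\smallskip
\emph{Case 1: $M \in \C_2 \cup \C_3$.} Here $H$ transitively permutes the summands of a decomposition $\bar{V} = V_1 \oplus \cdots \oplus V_t$, with $t \geqs 2$. Suppose $y$ fixes each summand. Then $x$ acts as a $t$-cycle, and we may assume $V_1z \ne 0$. There is a non-zero $w \in V_1z$, and a non-zero linear combination $\varphi$ of the $\varphi_a$ that vanishes on $V_2,\ldots,V_t$. Then $\varphi(wx^i)=0$ whenever $t \nmid i$, contrary to fullness.

So $y$ moves a summand, and therefore $\dim V_i \leqs \nu$. If $M \in \C_3$, then $t$ is prime and $y$ acts as a $t$-cycle, which gives the contradiction $d(y) \leqs \nu$. Hence $M \in \C_2$ and the decomposition is defined over $F$.

The element $y$ acts as the scalar $\b$ on all the summands outside a set $\Sigma$ of size at most $2\nu$. By transitivity, every cycle of $x$ on the summands meets $\Sigma$. Up to conjugacy, the pair $(x,y)$ is thus determined by the lengths of these cycles, the positions of $\Sigma$ in them, one matrix of size at most $\nu$ for each cycle, the scalar $\b$, and the matrix of $y$ on the sum of the members of $\Sigma$. This accounts for at most $n^{O(\nu)}Q^{O(\nu^4)} \leqs Q^{O(n^{2/5})}$ sequences.

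\smallskip
\emph{Case 2: $M \in \C_4$.} Write $V = V_1 \otimes V_2$ with $\dim V_2 \geqs \sqrt{n}$. By \eqref{e:tens}, $y$ acts as a scalar on $V_1$. An eigenvector of $x$ on the first factor then shows that $H$ is reducible on $\bar{V}$, a contradiction.

\smallskip
\emph{Case 3: $M \in \C_6 \cup \C_7 \cup \mathcal{S}$.} By (M3), $V$ is a fully deleted permutation module, and $x$ and $y$ are scalar multiples of permutations. The permutation for $y$ moves at most $2\nu+4$ points. Since $H$ is irreducible, it has an orbit containing all the points with at most one exception. So every cycle of $x$, except possibly one fixed point, meets the support of $y$. As in Case 1, this accounts for at most $n^{O(\nu)}Q^{O(\nu^2)}$ sequences.

\smallskip
\emph{Case 4: $M \in \C_5$.} In some basis, $x$ and $y$ are scalar multiples of matrices over a proper subfield $F_0$ of $F$. The dominant eigenvalue of the second matrix lies in $F_0$, so $z$ is defined over $F_0$. Hence $T_i = \lambda^iP_1B_iP_2$, where the $B_i$ are matrices over $F_0$, and $\lambda \in F$ and $P_1,P_2 \in \GL_{\nu}(F)$ do not depend on $i$. This accounts for at most $Q^{|J|\nu^2/2+O(\nu^2)}$ sequences.

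\smallskip
\emph{Case 5: $M \in \C_8$.} By (A2), we are in the linear case. The elements $x$ and $y$ are similarities of a non-degenerate symmetric, symplectic or unitary form $B$. The uniqueness of $\b$ implies that $E^{\perp} = V(y-\b)$ with respect to $B$. So $T_i = B_iP_1$, where $B_i = (B(w_ax^i,w_b))_{a,b}$ and $P_1 \in \GL_{\nu}(F)$ does not depend on $i$. The matrix $B_{-i}$ is determined by $B_i$, the type of $B$ and the multiplier of $x$. This accounts for at most $Q^{|J|\nu^2/2+O(\nu^2)}$ sequences.

\smallskip
In each case the proportion of sequences is $o(1)$, as required.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

Theorem \ref{t:main4} was proved in Section \ref{s:fpr}, and Corollary \ref{c:main3} is immediate from Theorem \ref{t:main1}.

\begin{proof}[Proof of Theorem \ref{t:main1}]
The conditions are invariant under conjugating $y$, so for necessity we may assume $\O = \la x,y\ra$. Then (i) holds because $\O$ is absolutely irreducible. If (ii) fails, then either $C_V(x) \cap C_V(y) \ne 0$, or $V = C_V(x) \oplus C_V(y)$ and hence $V = [V,x] \oplus [V,y]$. In the latter case, $\vartheta_x$ and $\vartheta_y$ have a common extension in $\Qu$, which is $\O$-invariant by Lemma \ref{l:quad}. Both alternatives are impossible.

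Conversely, assume (i) and (ii), and label the elements so that $\delta(y) \geqs \delta(x)$. Since they are not both nearly quadratic,
\[
n^{3/4} < \big(n-d(x)-d'(x)\big)+\big(n-d(y)-d'(y)\big) = 2s+\delta(x)+\delta(y) \leqs 2s+2\delta(y).
\]
If $s \geqs \frac{1}{4}n^{3/4}$, then Theorem \ref{t:main4} applies. Otherwise \eqref{e:dom} holds, and the result follows from Propositions \ref{p:case1} and \ref{p:case2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}]
Let $\nu_0$ be the least value of $\nu(y)$ for non-scalar $y \in \O$. Linear, unitary and symplectic groups contain transvections, and an odd-dimensional orthogonal group contains the negative of a reflection, so $\nu_0=1$ in these cases. In an even-dimensional orthogonal space, an isometry with $\nu=1$ is a reflection up to sign, or a transvection if $q$ is even. None of these lies in $\O$. Long root elements then show that $\nu_0=2$.

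Condition (i) of Theorem \ref{t:main1} holds for every $y \ne 1$ in $G$ if and only if $d(x) \leqs \nu_0$. In the even symplectic case, by considering transvections, we see that (ii) holds for every $y \ne 1$ if and only if $C_V(x)=0$. These conditions are necessary for all pairs. They are also sufficient, by Theorem \ref{t:main1}, because an element with $d(x) \leqs 2$ is not nearly quadratic.
\end{proof}

\end{document}
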